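\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Generating by Two Bernoulli Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every free ergodic action of a countably infinite group with positive Rokhlin entropy is generated by two Bernoulli factors. This follows from a theorem which says that a single partition can satisfy Krieger's generator theorem relative to one factor and Sinai's factor theorem relative to another.
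\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group, acting by measure preserving transformations on a standard probability space $(X,\cB,\mu)$. Throughout the paper, the action is essentially free and ergodic. A factor is a $G$-invariant sub-sigma-algebra of $\cB$, and a partition is a measurable function from $X$ to a countable set. We write $\gen{\alpha}$ for the factor generated by $\alpha$. Null sets are ignored, and logarithms are to base $2$.

A partition $\alpha$ is called $p$-Bernoulli if the functions $x\mapsto\alpha(gx)$, $g\in G$, are independent and have distribution $p$. If, in addition, $\gen\alpha$ is independent of a factor $\cE$, we say that $\alpha$ is $p$-Bernoulli over $\cE$. The Rokhlin entropy of the action relative to $\cE$ is
\[
h(X|\cE)=\inf\{H(\alpha) : \gen\alpha\vee\cE=\cB\},
\]
where $H$ is Shannon's entropy. We write $h(X)$ if $\cE$ is trivial. For amenable groups this is the usual relative Kolmogorov--Sinai entropy, see \cite{Se1}.

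By Sinai's theorem \cite{Si}, which Seward \cite{Se3} extended to all $G$, an action of positive entropy has non-trivial Bernoulli factors. How many of them are needed in order to recover the action? Smorodinsky and Thouvenot \cite{ST} gave the following bound.

\begin{thm}[Smorodinsky--Thouvenot] \label{thm:ST}
An ergodic transformation of positive entropy is generated by three Bernoulli factors.
\end{thm}

One factor is enough only for Bernoulli shifts, so the question that remains is whether two suffice. For amenable groups, a positive answer can be deduced from Austin's weak Pinsker theorem \cite{Au}: split the action as the product of a Bernoulli shift and an action of small entropy, and obtain a second Bernoulli factor by adding a code for the latter to some of the bits of the former. This argument is not available in general, since Bowen \cite{Bo2} found actions of free groups without the weak Pinsker property. We answer the question for every group, and also prescribe the two shifts.

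\begin{thm} \label{thm:two}
If $h(X)>0$, then the action is isomorphic to a joining of two Bernoulli shifts.

More precisely, suppose that $0<h(X)<\infty$, and let $p,q$ be probability vectors of finite positive entropy such that $H(p)+H(q)>h(X)$. If $G$ is amenable, assume also that $H(p),H(q)\leq h(X)$. Then there are a $p$-Bernoulli partition $\beta_1$ and a $q$-Bernoulli partition $\beta_2$ such that $\gen{\beta_1}\vee\gen{\beta_2}=\cB$.
\end{thm}

The conditions on $p$ and $q$ are sharp. If $\beta_1,\beta_2$ exist, then $h(X)\leq H(\beta_1\vee\beta_2)\leq H(p)+H(q)$. Equality throughout forces the action to be the direct product of the two shifts, because a generating partition whose entropy equals $h(X)<\infty$ is Bernoulli \cite{Se2}. The extra condition for amenable groups is needed because their factors cannot have larger entropy.

We derive Theorem \ref{thm:two} from a statement about an arbitrary pair of factors $\cE,\cF$. The relative form of Krieger's theorem \cite{Kr,Se1} gives a partition with distribution $p$ that generates together with $\cF$, provided that $h(X|\cF)<H(p)$. The relative form of Sinai's theorem \cite{Se3} gives a partition that is $p$-Bernoulli over $\cE$, provided that $H(p)\leq h(X|\cE)$. Our main result says that when both inequalities hold, the two partitions can be taken to be the same.

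\begin{thm} \label{thm:main}
Let $\cE,\cF$ be factors, and let $p$ be a probability vector of finite entropy such that
\[
h(X|\cF)<H(p)\leq h(X|\cE).
\]
Then there is a partition $\beta$ such that
\begin{enumerate}
\item $\beta$ is $p$-Bernoulli over $\cE$.
\item $\gen\beta\vee\cF=\cB$.
\end{enumerate}
If $G$ is not amenable, it is enough to assume that $h(X|\cF)<\min\{H(p),h(X|\cE)\}$.
\end{thm}

No inclusion between $\cE$ and $\cF$ is assumed. In the language of information theory, $\beta$ is a stationary message from which a receiver who knows $\cF$ recovers the point of $X$ with no error, while to an eavesdropper who knows $\cE$ it is exactly an i.i.d.\ process. Taking $\cE$ trivial, we see that every factor with $h(X|\cF)<h(X)$ generates $\cB$ together with a single Bernoulli factor. For a transformation of finite entropy, this applies to every factor of positive entropy. As far as we know, Theorem \ref{thm:main} is new also for $G=\bZ$. Its strict inequality cannot be made weak, as one sees by taking both factors to be trivial.

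Section \ref{sec:proof} contains the proofs of the two theorems. We encode the information that is missing from $\cF$ by bits, and mask these bits by a one-time pad \cite{Sh}. The pad has to be independent of $\cE$ and of the message, and yet known to the receiver. In general these demands cannot both be met exactly, so we construct pads that are exactly independent and approximately known. This gives a message that is exactly i.i.d.\ and can be decoded with a small error (Proposition \ref{prop:first}). The errors are then removed by a sequence of further messages, whose rates are summable (Proposition \ref{prop:second}).

The pads are constructed in Section \ref{sec:painting}. We paint a tower by a random function of the names of its columns, a technique used by Avni and Weiss \cite{AW} to construct generators. The estimate that makes the painted bits almost unbiased is the one-bit case of the leftover hash lemma \cite{BBR,ILL}. In place of the Shannon--McMillan theorem we use an ordering of the orbits. Invariant orders were used in entropy theory by Kieffer \cite{Ki}. Bounding Rokhlin entropy by means of them is due to Seward \cite{Se5}, and our order is a variant of the one in \cite{Se3}, with an additional averaging property. Section \ref{sec:prelim} collects the theorems that we quote and some elementary lemmas.

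\section{Preliminaries} \label{sec:prelim}

For a partition or a factor $\cA$, put
\[
h(\cA|\cE)=\inf\{H(\alpha):\cA\subset\gen\alpha\vee\cE\}.
\]
We write $H_2(\delta)$ for the entropy of the vector $(\delta,1-\delta)$. The proofs use the following three theorems. The first is from \cite{Se1}; its first part shows that replacing $H(\alpha)$ by $H(\alpha|\cE)$ in the definition of $h$ makes no difference.

\begin{thm}[Seward] \label{thm:Krieger}
\begin{enumerate}
\item For every partition $\xi$ and factor $\cE$, we have $h(\xi|\cE)\leq H(\xi|\cE)$.
\item If $h(X)<H(p)$, then there is a partition $\alpha$ with distribution $p$ such that $\gen\alpha=\cB$.
\end{enumerate}
\end{thm}

\begin{thm}[Seward \cite{Se3}] \label{thm:Sinai}
Let $\cE$ be a factor, and let $p$ be a finite or countable probability vector of finite entropy. If $H(p)\leq h(X|\cE)$, then there is a partition that is $p$-Bernoulli over $\cE$.
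\end{thm}

\begin{thm}[Seward \cite{Se4}, Bowen \cite{Bo1}] \label{thm:shifts}
Bernoulli shifts over $G$ whose bases have equal entropy are isomorphic. If $G$ is not amenable, then every non-trivial Bernoulli shift over $G$ factors onto every other one.
\end{thm}

Taking the join of two partitions shows that
\begin{equation} \label{eq:subadditive}
h(\cA\vee\cA'|\cE)\leq h(\cA|\cE)+h(\cA'|\cE\vee\gen\cA).
\end{equation}

\begin{lem} \label{lem:finite}
If $\cF$ is a factor and $h(\cF|\cE)>0$, then there is a finite $\cF$-measurable partition $\xi$ with $h(\xi|\cE)>0$.
\end{lem}

\begin{proof}
Suppose not. Let $\xi_1,\xi_2,\ldots$ be finite partitions that generate $\cF$. Given $\epsilon>0$, choose $\alpha_n$ with $\xi_n\subset\gen{\alpha_n}\vee\cE$ and $H(\alpha_n)<2^{-n}\epsilon$. The join of all the $\alpha_n$ has entropy at most $\epsilon$, and in particular it is countable modulo null sets. Hence $h(\cF|\cE)\leq\epsilon$ for every $\epsilon$, a contradiction.
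\end{proof}

Messages will be written in slots, and we allow several slots over a point.

\begin{defn}
Let $\cE$ be a factor.
\begin{enumerate}
\item A slot set is a measurable set $D\subset X\times\bN$ whose size $|D|=\sum_i\mu(D_i)$ is finite, where $D_i=\{x:(x,i)\in D\}$. It is $\cE$-measurable if all the $D_i$ are. A subset $A$ of $X$ is identified with $A\times\{1\}$.
\item A map $\theta:D\to X\times\bN$ is an $\cE$-map if $D$ can be divided into countably many $\cE$-measurable pieces, on each of which $\theta(x,i)=(gx,j)$ for some fixed $g$ and $j$.
\end{enumerate}
\end{defn}

An injective $\cE$-map preserves size, its image is $\cE$-measurable, and its inverse is an $\cE$-map.

\begin{lem} \label{lem:move}
If $D,D'$ are $\cE$-measurable slot sets and $|D|\leq|D'|$, then there is an injective $\cE$-map from $D$ to $D'$.
\end{lem}

\begin{proof}
Go over the triples $(g,i,j)$ one at a time. At the turn of $(g,i,j)$, match $(x,i)\in D$ with $(gx,j)\in D'$ whenever both are still unmatched. If at the end a part of $D$ of positive size is unmatched, then so is a part of $D'$. By ergodicity, some triple carries a non-null subset of the first part into the second. This is impossible, since that triple has had its turn.
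\end{proof}

\begin{defn}
A bit field on a slot set $D$ is a measurable function $b:D\to\bZ/2$. We extend it by a blank symbol outside $D$, and denote the factor generated by the partitions $b(\cdot,i)$ by $\gen b$.

We say that $b$ is fair over $\cE$ if $D$ is $\cE$-measurable and, conditioned on $\cE$, the bits $b(gx,i)$, where $(g,i)$ runs over the pairs with $(gx,i)\in D$, are independent and uniformly distributed.
\end{defn}

Equivalently, for every non-empty finite $K\subset G\times\bN$ and every $Z\in\cE$ on which $(gx,i)\in D$ for all $(g,i)\in K$,
\begin{equation} \label{eq:fair}
\int_Z\prod_{(g,i)\in K}(-1)^{b(gx,i)}\,d\mu(x)=0.
\end{equation}

\begin{lem} \label{lem:fields}
Let $b$ be a bit field on an $\cE$-measurable slot set $D$.
\begin{enumerate}
\item If $b$ is fair over $\cE$, then so is $b+y$ for every $\cE$-measurable bit field $y$ on $D$, and so is $b\circ\theta$ for every injective $\cE$-map $\theta$ into $D$.
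\item Suppose that $b$ is fair over $\cE$. Let $b'$ be a bit field on an $\cE$-measurable slot set disjoint from $D$, which is fair over a factor containing $\cE\vee\gen b$. Then the union of $b$ and $b'$ is fair over $\cE$. Also, an increasing union of a sequence of fields that are fair over $\cE$ is fair over $\cE$.
\item $h(X|\cE\vee\gen b)\geq h(X|\cE)-|D|$.
\item If $|\{b=1\}|\leq\delta|D|$ and $\delta\leq1/2$, then $h(\gen b|\cE)\leq H_2(\delta)|D|$.
\end{enumerate}
\end{lem}

\begin{proof}
The claim about $b+y$ and the second part are immediate from (\ref{eq:fair}). For $b\circ\theta$, write $\theta(gx,i)=(g'x,j)$. The pair $(g',j)$ is an $\cE$-measurable function of $x$. Since the action is free and $\theta$ is injective, distinct pairs $(g,i)$ give distinct pairs $(g',j)$, and fairness follows.

Almost every $x$ has finitely many slots over it, so $x\mapsto(b(x,i))_i$ is a countable partition. Its entropy conditioned on $\cE$ is at most $\sum_i\mu(D_i)H_2(\delta_i)$, where $\delta_i$ is the proportion of $D_i$ on which $b(\cdot,i)=1$. The last two parts now follow from Theorem \ref{thm:Krieger}, inequality (\ref{eq:subadditive}), and the concavity of $H_2$.
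\end{proof}

\begin{lem} \label{lem:coins}
Let $A\in\cE$ have measure $\rho>0$, where $H_2(\rho)+2\rho\leq h(X|\cE)$, and let $s:A\to[0,1)$ be $\cE$-measurable. There is a bit field $e$ on $A$ such that, conditioned on $\cE$, the bits $e(gx)$ with $gx\in A$ are independent, and $e(gx)=1$ with probability $s(gx)$.
\end{lem}

\begin{proof}
The vector $(1-\rho,\rho/2,\rho/4,\ldots)$ on $\{0,1,2,\ldots\}$ has entropy $H_2(\rho)+2\rho$. By Theorem \ref{thm:Sinai}, it is the distribution of a partition $\eta$ that is Bernoulli over $\cE$. Let $A'=\{\eta\neq0\}$, and let $\cE'$ be the factor generated by $\cE$ and $A'$. Conditioned on $\cE'$, the values $\eta(gx)$ with $gx\in A'$ are independent, and each is equal to $n$ with probability $2^{-n}$.

Choose an injective $\cE'$-map $\theta:A\to A'$. As in the previous proof, the values $\eta(\theta(gx))$ with $gx\in A$ are also conditionally independent, with the same distribution. Let $e(x)$ be the digit in place $\eta(\theta x)$ of the binary expansion of $s(x)$. Then $e$ has the required distribution conditioned on $\cE'$. As this distribution is $\cE$-measurable, it is also the distribution conditioned on $\cE$.
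\end{proof}

From now on, $\cO$ denotes a factor generated by a non-trivial finite Bernoulli partition. We use two of its properties. First, $\mu$ is non-atomic on $\cO$. Second, since Bernoulli shifts are essentially free, there is an increasing sequence of finite $\cO$-measurable partitions $\zeta_l$ that separates the points of almost every orbit.

\begin{defn}
A tower of height $N$ filling a set $S\in\cO$ consists of a base $A\in\cO$ and injective $\cO$-maps $\theta_1=\mathrm{id},\theta_2,\ldots,\theta_N:A\to S$ whose images partition $S$. If $S$ is not mentioned, then $S=X$. The column over $a\in A$ is the sequence $(\theta_1a,\ldots,\theta_Na)$, and its $\xi$-name is $\nu_\xi(a)=(\xi(\theta_1a),\ldots,\xi(\theta_Na))$.
\end{defn}

By Lemma \ref{lem:move}, every non-null set in $\cO$ is filled by towers of all heights.

\begin{lem} \label{lem:code}
Let $\cF\supset\cO$ be a factor, and let $D$ be an $\cO$-measurable slot set with $|D|>h(X|\cF)$. Then there is a bit field $y$ on $D$ such that $\cF\vee\gen y=\cB$.
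\end{lem}

\begin{proof}
Choose $\alpha$ and $N$ such that $\cF\vee\gen\alpha=\cB$ and $H(\alpha)+1/N<|D|$, and take a tower of height $N$ with base $A$. With respect to the normalized measure on $A$, the entropy of $\nu_\alpha$ is at most $NH(\alpha)$. Hence there is a binary prefix-free code for $\nu_\alpha$ of mean length at most $NH(\alpha)+1$. Let $L_j\subset A$ be the set of points whose codeword has at least $j$ bits, and let $y_j:L_j\to\bZ/2$ be the $j$-th bit. Then $\sum_j\mu(L_j)<|D|$.

Put $\cG_j=\cO\vee\gen{y_1}\vee\ldots\vee\gen{y_{j-1}}$. Since the code is prefix-free, $L_j\in\cG_j$. Using Lemma \ref{lem:move}, choose successively injective $\cG_j$-maps
\[
\sigma_j:L_j\to D\setminus\bigcup_{i<j}\sigma_iL_i .
\]
Define $y$ by $y\circ\sigma_j=y_j$, and let $y=0$ on the unused slots. By induction, $\cG_j\subset\cO\vee\gen y$ for all $j$. Thus $\nu_\alpha$, and hence $\alpha$, is measurable with respect to $\cO\vee\gen y$.
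\end{proof}

\section{Ordering, Painting and Correcting} \label{sec:painting}

Although towers are $\cO$-measurable, their columns can be made to average functions that are not.

\begin{lem} \label{lem:average}
Let $S\in\cO$ be non-null, let $\phi:S\to[0,1]$ be $\cB$-measurable with mean $\overline\phi$, and let $m\geq1$. There is a tower of height $m$ filling $S$, with base $A$, such that
\[
\frac1{\mu(A)}\int_A\Bigl|\frac1m\sum_{i=1}^m\phi(\theta_ia)-\overline\phi\Bigr|^2d\mu(a)\leq\frac2m.
\]
\end{lem}

\begin{proof}
Start with any tower of height $m$ filling $S$, and let $\Gamma$ be the group of bijective $\cO$-maps from its base $A$ to itself. We claim that $\Gamma$ is ergodic on $A$ with respect to $\cB$. For $g\neq1_G$, the partitions $\zeta_l$ show that $A\cap g^{-1}A$ is a countable union of sets $W\in\cO$ with $gW\cap W=\emptyset$. The map that exchanges $W$ with $gW$ by means of $g$, and fixes the other points, is in $\Gamma$. So a $\Gamma$-invariant set $Z\subset A$ satisfies $gZ\cap A\subset Z$ for all $g$. Thus $Z=GZ\cap A$, which is null or conull in $A$.

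Give $A$ its normalized measure. If $f\in L^2(A)$ has mean zero, then the vector of least norm in the closed convex hull of $\{f\circ\gamma:\gamma\in\Gamma\}$ is $\Gamma$-invariant, and hence is zero. Therefore $\inf_\gamma\int(f\circ\gamma)f'\leq0$ for every real $f'\in L^2(A)$.

Let $f_i$ be $\phi\circ\theta_i$ minus its mean, so $\|f_i\|_2\leq1$. For $i=2,\ldots,m$ in turn, replace $\theta_i$ by a suitable $\theta_i\circ\gamma$ so that $\int f_i(f_1+\ldots+f_{i-1})\leq1/2$. Then $\|f_1+\ldots+f_m\|_2^2\leq2m$, as required.
\end{proof}

\begin{prop} \label{prop:order}
There are towers $\cT_n$, with bases $A_n$ and heights $N_n\to\infty$, and a linear order $<$ on almost every orbit, such that
\begin{enumerate}
\item Every column of $\cT_n$ is an interval of the order, listed increasingly. Every column of $\cT_{n+1}$ is a union of columns of $\cT_n$.
\item There are $\cO$-measurable functions $u_n$ from $X$ to finite linearly ordered sets such that, for every $g$, the indicator of $\{x:u_n(gx)<u_n(x)\}$ converges almost everywhere to that of $\{x:gx<x\}$. In particular, the latter set is in $\cO$.
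\item Let $\bE_n\phi(x)$ be the average of $\phi$ over the column of $\cT_n$ that contains $x$. For every $\phi\in L^1(X,\cB,\mu)$, the functions $\bE_n\phi$ converge almost everywhere and in $L^1$ to an $\cO$-measurable function.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate $G=\{g_1,g_2,\ldots\}$. Let $\phi_1,\phi_2,\ldots$ list the indicators of a countable dense family in $\cB$, each appearing infinitely often. Together with $\cT_n$ we construct a label $\lambda_n$. This is an $\cO$-measurable function from $X$ to a finite linearly ordered set, and it is constant on the columns of $\cT_n$. Let $\cT_1$ have height $1$, and let $\lambda_1$ be constant.

\begin{enumerate}
\item {\it Stacking the columns.} For each value $\ell$ of $\lambda_n$, apply Lemma \ref{lem:average} to the set $A_n\cap\{\lambda_n=\ell\}$ and the function $\bE_n\phi_n$, with $m=n+1$. Each of the resulting columns consists of $n+1$ points of $A_n$; concatenate the columns of $\cT_n$ over them. This defines $\cT_{n+1}$. The label $\lambda_n$ is constant on its columns, and $\bE_{n+1}\phi_n$ is within $L^2$-distance $\sqrt{2/(n+1)}$ of a function of $\lambda_n$.

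\item {\it Refining the labels.} Let $\lambda_{n+1}(x)=(\lambda_n(x),\zeta_l(a))$, ordered lexicographically, where $a$ is the base point of the column of $\cT_{n+1}$ that contains $x$. Take $l$ so large that, for every $j\leq n$, the following event has measure less than $2^{-n}$: the points $x$ and $g_jx$ lie in different columns of $\cT_{n+1}$, but have the same value of $\lambda_{n+1}$.

\item {\it Defining the order.} Let $u_n(x)$ be the pair consisting of $\lambda_n(x)$ and the position of $x$ in its column of $\cT_n$, ordered lexicographically. By the Borel--Cantelli lemma, in almost every orbit, any two distinct points either lie in a common column at some stage, or have different labels at some stage. Either condition persists once it occurs, and from then on the values of $u_n$ at the two points satisfy a fixed strict inequality. These inequalities define a linear order for which the second claim holds.

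\item {\it The remaining claims.} Suppose that $x<z<x'$, where $x$ and $x'$ lie in one column of $\cT_n$. For all large $m$ we have $u_m(x)<u_m(z)<u_m(x')$, and so $\lambda_m(z)=\lambda_m(x)$. Hence, for large $m$, the point $z$ lies in the column of $\cT_m$ that contains $x$ and $x'$, in a position between them. A column of $\cT_n$ occupies consecutive positions there, so $z$ belongs to it. This proves the first claim.

The operators $\bE_n$ are conditional expectations with respect to a decreasing sequence of sigma-algebras, so $\bE_n\phi$ converges by the reverse martingale theorem. The first step shows that the limit is $\cO$-measurable when $\phi$ is one of the $\phi_j$. These functions span a dense subspace of $L^1$, which gives the third claim.\qedhere
\end{enumerate}
\end{proof}

Fix these towers and this order, and a factor $\cE\supset\cO$.

\begin{defn}
For a finite partition $\xi$ and $g\in G$, let $\xi^g(x)$ be $\xi(gx)$ if $gx<x$, and a new symbol otherwise. The past of $\xi$ is the sigma-algebra $\cP_\xi$ generated by $\cE$ and the partitions $\xi^g$, $g\in G$.
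\end{defn}

Thus $\cP_\xi$ records $\cE$ and the values of $\xi$ at the points that precede $x$. It is not invariant. However, since the order is transitive, if $f$ is $\cP_\xi$-measurable, then so is the restriction of $x\mapsto f(gx)$ to the set $\{gx<x\}$. The next lemma is a case of Seward's bound \cite{Se5,Se3}; we include its proof.

\begin{lem} \label{lem:past}
For every finite partition $\xi$, we have $h(\xi|\cE)\leq H(\xi|\cP_\xi)$.
\end{lem}

\begin{proof}
Define $\xi^{g,n}$ and $\cP^n$ like $\xi^g$ and $\cP_\xi$, with the condition $u_n(gx)<u_n(x)$ in place of $gx<x$. For a value $\ell$ of $u_n$, let $\xi_\ell$ be equal to $\xi$ on $\{u_n=\ell\}$ and blank elsewhere, and let $\cE_\ell=\cE\vee\bigvee_{\ell'<\ell}\gen{\xi_{\ell'}}$. The sigma-algebras $\cE_\ell$ and $\cP^n$ have the same restriction to the set $\{u_n=\ell\}$, and this set is in $\cE$. By (\ref{eq:subadditive}) and Theorem \ref{thm:Krieger}, for every finite $K\subset G$,
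\[
h(\xi|\cE)\leq\sum_\ell H(\xi_\ell|\cE_\ell)=H(\xi|\cP^n)\leq H\Bigl(\xi\Bigm|\cE\vee\bigvee_{g\in K}\xi^{g,n}\Bigr).
\]
The partitions $\xi^{g,n}$ take values in a fixed finite set and converge almost everywhere to $\xi^g$. Let $n\to\infty$, and then let $K$ increase to $G$.
\end{proof}

\begin{lem}[Painting] \label{lem:painting}
Let $\xi$ be a finite partition with $h(\xi|\cE)>0$, and let $\delta>0$. For every large enough $n$, there are a non-null set $A\subset A_n$ in $\cO$, and a function $\psi$ from the $\xi$-names of $\cT_n$ to $\bZ/2$, such that the bit field $t=\psi\circ\nu_\xi$ on $A$ satisfies
\[
\int_A\bigl|\bE[(-1)^t|\cP_\xi]\bigr|\,d\mu\leq\delta\mu(A).
\]
\end{lem}

\begin{proof}
Let $I$ be the information function of $\xi$ conditioned on $\cP_\xi$; that is, $I(x)=-\log\mu(\xi=j|\cP_\xi)(x)$ when $\xi(x)=j$. It is non-negative and integrable, and its integral is positive by Lemma \ref{lem:past}. By Proposition \ref{prop:order}, the set $Z=\{\lim_n\bE_nI>0\}$ is non-null, belongs to $\cO$, and is a union of columns of each of the towers. Put $A=A_n\cap Z$. For $a\in A$, let $\pi_a(w)=\mu(\nu_\xi=w|\cP_\xi)(a)$.

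Columns are intervals, so the points that precede $\theta_ia$ are those that precede $a$, together with $\theta_1a,\ldots,\theta_{i-1}a$. Since $\theta_i$ is an $\cO$-map and $\cE$ is invariant, $\theta_i$ pulls back the restriction of $\cP_\xi$ to $\theta_iA$ to the sigma-algebra on $A$ generated by $\cP_\xi$ and $\xi\circ\theta_1,\ldots,\xi\circ\theta_{i-1}$. As $\theta_i$ preserves measure, the chain rule gives
\[
\pi_a(\nu_\xi(a))=\prod_{i=1}^{N_n}2^{-I(\theta_ia)}=2^{-N_n\bE_nI(a)}.
\]
Consequently,
\begin{equation} \label{eq:collision}
\frac1{\mu(A)}\int_A\sum_w\pi_a(w)^2\,d\mu
=\frac1{\mu(A)}\int_A\pi_a(\nu_\xi(a))\,d\mu
=\frac1{\mu(Z)}\int_Z2^{-N_n\bE_nI}\,d\mu.
\end{equation}
By bounded convergence, this is less than $\delta^2$ if $n$ is large.

Now choose the values $\psi(w)$ independently and uniformly. For each $a$, the expectation over $\psi$ of $\bigl(\sum_w\pi_a(w)(-1)^{\psi(w)}\bigr)^2$ is $\sum_w\pi_a(w)^2$. By (\ref{eq:collision}), there is a $\psi$ for which the mean square of $\bE[(-1)^t|\cP_\xi]$ on $A$ is less than $\delta^2$. The Cauchy--Schwarz inequality finishes the proof.
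\end{proof}

The painted field is only almost fair, and one cannot ask for more. For example, suppose that $\cF$ is generated by a fair coin process and $\cE$ by a copy of it with a little independent noise. Then conditional expectation on $\cE$ is injective on $L^2(\cF)$, so no non-trivial set in $\cF$ is independent of $\cE$. We therefore correct the field by flipping a few bits, using coins that need not be $\cF$-measurable.

\begin{prop}[Correcting] \label{prop:pad}
Let $\cE,\cF\supset\cO$ be factors with $h(\cF|\cE)>0$, and let $\delta>0$. There are sets $A\in\cO$ of arbitrarily small positive measure, carrying bit fields $c$ and $t$, such that
\begin{enumerate}
\item $c$ is fair over $\cE$.
\item $t$ is $\cF$-measurable.
\item $\mu\{c\neq t\}\leq\delta\mu(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:finite}, there is a finite $\cF$-measurable partition $\xi$ with $h(\xi|\cE)>0$. Take $A$ and $t$ from Lemma \ref{lem:painting}; then $t$ is $\cF$-measurable. Since $\rho=\mu(A)\leq1/N_n$, we can make $\rho$ as small as we wish. We require that $H_2(\rho)+3\rho\leq h(\xi|\cE)$.

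\begin{enumerate}
\item {\it The bias.} Regard $t$ as a partition of $X$ that is blank outside $A$, and let $\cQ$ be its past. If $a'<a$ are points of $A$, then the whole column over $a'$ precedes $a$. Hence $\cQ\subset\cP_\xi$ on $A$. Put $\tau=(-1)^t$ and $r=\bE[\tau|\cQ]$ on $A$. By Lemma \ref{lem:painting}, $\int_A|r|\,d\mu\leq\delta\rho$. Define functions on $A$ by
\[
s=\begin{cases}|r|/(1+|r|)&\text{if }\tau r>0,\\0&\text{otherwise,}\end{cases}
\qquad\qquad m=\tau(1-2s).
\]
Where $r\neq0$, the probability that $\tau r>0$, conditioned on $\cQ$, is $(1+|r|)/2$. Thus $\bE[s|\cQ]=|r|/2$ and $\bE[\tau s|\cQ]=r/2$, and so
\begin{equation} \label{eq:martingale}
\bE[m|\cQ]=0\quad\text{on }A.
\end{equation}

\item {\it The flips.} Let $\cE'=\cE\vee\gen t$. This factor contains $\cQ$, so $s$ is $\cE'$-measurable. By Lemma \ref{lem:fields},
\[
h(X|\cE')\geq h(X|\cE)-\rho\geq h(\xi|\cE)-\rho\geq H_2(\rho)+2\rho.
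\]
Apply Lemma \ref{lem:coins} to $\cE'$ and $s$ to get a bit field $e$, and put $c=t+e$. Then $\mu\{c\neq t\}=\int_As\,d\mu\leq\delta\rho/2$.

\item {\it Fairness.} We check (\ref{eq:fair}). Let $K\subset G$ be finite and non-empty, and let $Z\in\cE$ satisfy $gZ\subset A$ for all $g\in K$. Split $Z$ according to which of the points $gx$, $g\in K$, is last in the order; the pieces are in $\cE$. By translating each piece, we may assume that $1_G\in K$, and that $gx<x$ for all $x\in Z$ and $g\in K\setminus\{1_G\}$. Conditioning on $\cE'$ gives
\[
\int_Z\prod_{g\in K}(-1)^{c(gx)}\,d\mu=\int_Z m(x)\prod_{g\in K\setminus\{1_G\}}m(gx)\,d\mu.
\]
For $g\neq1_G$, the number $m(gx)$ is determined by $t(gx)$ and $r(gx)$. Both are $\cQ$-measurable on $Z$, because $gx<x$ there. Since $Z\in\cQ$, the integral vanishes by (\ref{eq:martingale}).\qedhere
\end{enumerate}
\end{proof}

\section{Proofs of Theorems \ref{thm:two} and \ref{thm:main}} \label{sec:proof}

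The first step is to send a given message by a fair field, with a small decoding error. Proposition \ref{prop:pad} gives no lower bound on the size of the pad, so we use it in an exhaustion argument.

\begin{prop} \label{prop:first}
Let $\cE,\cF\supset\cO$ be factors, let $D$ be an $\cO$-measurable slot set with $|D|<h(X|\cE)$, and let $y$ be a bit field on $D$ such that $\cF\vee\gen y=\cB$. For every $\delta>0$ there are bit fields $b,t$ on $D$ such that $b$ is fair over $\cE$, $t$ is $\cF$-measurable, and
\[
|\{b+t\neq y\}|\leq\delta|D|.
\]
\end{prop}

\begin{proof}
Decreasing $\delta$, we may assume that $\delta\leq1/2$ and that
\begin{equation} \label{eq:gap}
|D|+H_2(\delta)|D|<h(X|\cE).
\end{equation}
A partial solution is a triple $(D',b,t)$, where $D'\subset D$ is $\cO$-measurable, $b$ is a bit field on $D'$ that is fair over $\cE$, $t$ is an $\cF$-measurable bit field on $D'$, and $|\{b+t\neq y\}|\leq\delta|D'|$. The empty triple is a partial solution. Order the partial solutions by extension, modulo null sets. Every non-empty chain has an upper bound, namely the union of an increasing sequence in it whose sizes tend to the supremum of the sizes. By Zorn's lemma there is a maximal partial solution $(D',b,t)$. We assume that $|D'|<|D|$ and derive a contradiction.

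Let $\cE'=\cE\vee\gen b\vee\gen{y|_{D\setminus D'}}$. This factor is generated by $\cE$ and one bit field on $D$, so
\[
h(X|\cE')\geq h(X|\cE)-|D|
\]
by Lemma \ref{lem:fields}. Let $z=b+t+y$ on $D'$. The factor $\cE'\vee\cF\vee\gen z$ contains $\cF$ and all of $y$, so it is equal to $\cB$. By the last part of the same lemma,
\[
h(X|\cE'\vee\cF)\leq H_2(\delta)|D|.
\]
On the other hand, (\ref{eq:subadditive}) gives $h(X|\cE')\leq h(\cF|\cE')+h(X|\cE'\vee\cF)$. Comparing these three inequalities with (\ref{eq:gap}), we get $h(\cF|\cE')>0$.

Apply Proposition \ref{prop:pad} to $\cE'$ and $\cF$, with a set of measure at most $|D\setminus D'|$, and move this set into $D\setminus D'$ by an injective $\cO$-map. We obtain an $\cO$-measurable set $D''\subset D\setminus D'$ of positive size and bit fields $c,t''$ on it. The field $c$ is fair over $\cE'$, the field $t''$ is $\cF$-measurable, and $|\{c\neq t''\}|\leq\delta|D''|$.

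Put $b''=c+y$ on $D''$. Since $y|_{D''}$ is $\cE'$-measurable, $b''$ is fair over $\cE'$, and so the union of $b$ and $b''$ is fair over $\cE$. Moreover, $b''+t''\neq y$ exactly where $c\neq t''$. We have extended $(D',b,t)$ to $D'\cup D''$, contrary to maximality.
\end{proof}

The second step removes the error. We keep some of the slots in reserve for later messages, so that no bit is changed after it has been written.

\begin{prop} \label{prop:second}
Let $\cE,\cF\supset\cO$ be factors, and let $D$ be an $\cO$-measurable slot set such that $h(X|\cF)<|D|<h(X|\cE)$. Then there is a bit field $b$ on $D$ that is fair over $\cE$ and satisfies $\cF\vee\gen b=\cB$.
\end{prop}

\begin{proof}
Let $B_1,B_2,\ldots$ be dense in $\cB$. We construct $\cO$-measurable slot sets $D=R_1\supset R_2\supset\ldots$. At the beginning of stage $n$, the field $b$ is defined on $D\setminus R_n$ and is fair over $\cE$. Let $\cE_n$ and $\cF_n$ be the factors obtained by adjoining this field to $\cE$ and to $\cF$. We maintain the inequality
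\begin{equation} \label{eq:reserve}
h(X|\cF_n)<|R_n|,
\end{equation}
which holds for $n=1$. By Lemma \ref{lem:fields}, we also have
\[
h(X|\cE_n)\geq h(X|\cE)-|D\setminus R_n|>|R_n|.
\]

\begin{enumerate}
\item {\it The message.} Choose an $\cO$-measurable set $D^n\subset R_n$ such that
\[
\max\{h(X|\cF_n),|R_n|/2\}<|D^n|<|R_n|,
\]
and put $R_{n+1}=R_n\setminus D^n$. By Lemma \ref{lem:code}, there is a bit field $y$ on $D^n$ with $\cF_n\vee\gen y=\cB$.

\item {\it The tolerance.} There is a finite set $K\subset G\times\bN$ such that each of $B_1,\ldots,B_n$ is within measure $1/n$ of a finite Boolean combination of sets in $\cF_n$ and the sets $\{x:y(gx,i)=1\}$, $(g,i)\in K$. Choose $0<\delta\leq1/2$ such that
\[
\delta|K||D^n|<1/n\qquad\text{and}\qquad H_2(\delta)|D^n|<|R_{n+1}|.
\]

\item {\it Extending the field.} Apply Proposition \ref{prop:first} to $\cE_n,\cF_n,D^n,y$ and $\delta$. This defines $b$ on $D^n$, along with an $\cF_n$-measurable field $t$. By Lemma \ref{lem:fields}, the extended field is fair over $\cE$. The field $y'=b+t$ on $D^n$ is $\cF_{n+1}$-measurable, and differs from $y$ on a set of size at most $\delta|D^n|$. Since $\cF_{n+1}\vee\gen{y+y'}=\cB$, we get
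\[
h(X|\cF_{n+1})\leq H_2(\delta)|D^n|<|R_{n+1}|,
\]
which is (\ref{eq:reserve}) for $n+1$. Replacing $y$ by $y'$ in the Boolean combinations of the previous step shows that each of $B_1,\ldots,B_n$ is within measure $2/n$ of a set in $\cF_{n+1}$.
\end{enumerate}

Since $|R_{n+1}|<|R_n|/2$, in the limit $b$ is defined on almost all of $D$, and it is fair over $\cE$. The factor $\cF\vee\gen b$ contains all the $\cF_n$. Hence it contains all the $B_j$, and is equal to $\cB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M=\min\{H(p),h(X|\cE)\}$. Under either assumption, there is a number $a$ with $h(X|\cF)<a<M$. Take an integer $k>a$ so large that $\rho=a/k$ satisfies $a+H_2(\rho)<M$. By Theorem \ref{thm:Sinai}, there is a partition $\omega:X\to\{0,1\}$ that is $(1-\rho,\rho)$-Bernoulli over $\cE$. Put
\[
\cO=\gen\omega,\qquad D=\{\omega=1\}\times\{1,\ldots,k\}.
\]
Then $|D|=a$, and
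\[
h(X|\cF\vee\cO)<a<h(X|\cE)-H_2(\rho)\leq h(X|\cE\vee\cO).
\]
Proposition \ref{prop:second} gives a bit field $b$ on $D$ that is fair over $\cE\vee\cO$ and satisfies $\cF\vee\cO\vee\gen b=\cB$.

Let $\beta'(x)$ be the word $(b(x,1),\ldots,b(x,k))$ if $\omega(x)=1$, and a blank otherwise. Conditioned on $\cE$, the values $\omega(gx)$ are i.i.d. Conditioned on $\cE$ and on all these values, the non-blank words are independent and uniform. Hence $\beta'$ is Bernoulli over $\cE$, and $H(\beta')=H_2(\rho)+a<M$. Since $\beta'$ determines $\omega$, we have $\cF\vee\gen{\beta'}=\cB$.

It remains to obtain the distribution $p$. We have
\[
h(X|\cE\vee\gen{\beta'})\geq h(X|\cE)-H(\beta')>0.
\]
We claim that there is a partition $\beta''$ of entropy $H(p)-H(\beta')$ that is Bernoulli over $\cE\vee\gen{\beta'}$. If $H(p)\leq h(X|\cE)$, this is Theorem \ref{thm:Sinai}. If $G$ is not amenable, that theorem gives some non-trivial partition that is Bernoulli over $\cE\vee\gen{\beta'}$, and Theorem \ref{thm:shifts} gives $\beta''$ inside the factor that it generates.

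The partition $\beta'\vee\beta''$ is Bernoulli over $\cE$ and has entropy $H(p)$. By Theorem \ref{thm:shifts}, the factor $\gen{\beta'\vee\beta''}$ is generated by a $p$-Bernoulli partition $\beta$. This partition has both of the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Suppose first that $0<h(X)<\infty$. The numbers $M_1=\min\{H(p),h(X)\}$ and $M_2=\min\{H(q),h(X)\}$ are positive, and their sum is greater than $h(X)$. Choose finite probability vectors $p',q'$ such that
\[
H(p')<M_1,\qquad H(q')<M_2,\qquad H(p')+H(q')>h(X).
\]
By Theorem \ref{thm:Krieger}, there is a generating partition $\alpha_1\vee\alpha_2$ with distribution $p'\times q'$. We replace its two coordinates one after the other, using Theorem \ref{thm:main} with $\cE$ trivial. Since $h(X|\gen{\alpha_2})\leq H(p')<M_1$, there is a $p$-Bernoulli partition $\beta_1$ with $\gen{\beta_1}\vee\gen{\alpha_2}=\cB$. Now $h(X|\gen{\beta_1})\leq H(q')<M_2$, so there is a $q$-Bernoulli partition $\beta_2$ with $\gen{\beta_1}\vee\gen{\beta_2}=\cB$. Vectors with $H(p)=H(q)=h(X)$ satisfy the assumptions for every $G$, so this also proves the first assertion when the entropy is finite.

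Finally, suppose that $h(X)=\infty$. By (\ref{eq:subadditive}), the entropy relative to the factor generated by any finite partition is infinite. Let $\xi_1,\xi_2,\ldots:X\to\bZ/2$ generate $\cB$. Using Theorem \ref{thm:Sinai}, choose successively partitions $\gamma_n:X\to\bZ/2$ such that $\gamma_n$ is $(\frac12,\frac12)$-Bernoulli over the factor generated by $\xi_1,\ldots,\xi_n,\gamma_1,\ldots,\gamma_{n-1}$. Then $\gamma_n+\xi_n$ is $(\frac12,\frac12)$-Bernoulli over the same factor. Therefore each of the sequences $(\gamma_n)_n$ and $(\gamma_n+\xi_n)_n$ generates a Bernoulli shift with base $(\bZ/2)^{\bN}$. Together they determine all the $\xi_n$, and so they generate $\cB$.
\end{proof}

\end{document}
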